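\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\def\la{\lambda}\def\al{\alpha}\def\eps{\varepsilon}
\def\up{\uparrow}\def\dn{\downarrow}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}
\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cU{\mathcal U}\def\cM{\mathcal M}
\def\su{\mathsf u}\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sD{\mathsf D}
\def\sH{\mathsf H}\def\sK{\mathsf K}\def\sT{\mathsf T}\def\sZ{\mathsf Z}
\def\bC{\mathbf C}

\begin{document}

\title{Correlation functions of the Hubbard chain\\ at arbitrary filling in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute all equal-time correlation functions of the Lieb--Wu ground state of the one-dimensional Hubbard model in the thermodynamic limit, for every repulsion $U>0$, every filling and every non-zero magnetization. Each of them is an absolutely convergent series of multiple integrals of Pfaffians, divided by a Fredholm determinant, and depends on the state only through its two Fermi boundaries. This carries over to a nested Bethe ansatz model the programme of Kitanine, Maillet and Terras for the XXZ chain. The main tools are a solution of the inverse problem in a shuffle algebra and a Pfaffian formula for scalar products.
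\end{abstract}

\section{Introduction}

The Hubbard ring with $L$ sites in a magnetic field $h$ has the Hamiltonian
\begin{equation}
H=\sum_{x=0}^{L-1}\Big\{-\sum_{\sigma=\up,\dn}\big(c^\dagger_{x\sigma}c_{x+1,\sigma}+c^\dagger_{x+1,\sigma}c_{x\sigma}\big)+Un_{x\up}n_{x\dn}-\frac h2(n_{x\up}-n_{x\dn})\Big\}.
\end{equation}
We take $U=4u>0$. We consider $N$ electrons, $M$ of them with spin down; by symmetry one may assume $2M\le N\le L$. Lieb and Wu \cite{LW68} described the lowest state of this sector by real momenta $k_1<\dots<k_N$ and real spin rapidities $\Lambda_1<\dots<\Lambda_M$. These \emph{Lieb--Wu states} are defined precisely in Section 2.

Our purpose is to compute their complete reduced density matrices as $L\to\infty$. Put $K_n(x)=nu/\pi(x^2+n^2u^2)$.

\begin{theorem}\label{main}
Let $O$ be an operator on the sites $0,\dots,m-1$ that conserves $N$ and $M$. Let $R^O_{p,q}(k_1,\dots,k_p;\Lambda_1,\dots,\Lambda_q)$ be the functions \eqref{Rdef}. They depend only on $O$ and $U$, and they are finite sums of residues of the Pfaffians \eqref{near}. For every sequence of Lieb--Wu states with
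\[
L\to\infty,\qquad \liminf N/L>0,\qquad k_N\to k_0,\qquad \Lambda_M\to\Lambda_0<\infty,
\]
one has
\begin{equation}\label{result}
\lim\frac{\langle\Psi|O|\Psi\rangle}{\langle\Psi|\Psi\rangle}
=\frac1{\det(1+\mathcal K)}\sum_{p,q\ge0}\frac{(-U/\pi)^q}{p!\,q!}
\int\limits_{[-k_0,k_0]^p}\!\frac{d^pk}{(2\pi)^p}\int\limits_{[-\Lambda_0,\Lambda_0]^q}\!d^q\Lambda\;R^O_{p,q}.
\end{equation}
Here $\mathcal K$ is the non-negative operator on $L^2(-\Lambda_0,\Lambda_0)$ with kernel
$\int_{|x|>\sin k_0}K_1(\Lambda-x)K_1(x-\Lambda')\,dx$. The series converges absolutely for all $U,k_0,\Lambda_0$.
\end{theorem}

Operators that change $N$ or $M$ have zero mean value, so this covers all correlation functions. If the magnetization per site stays away from zero, then $\Lambda_M$ is bounded, and every sequence has a subsequence to which the theorem applies.

Let us recall what was known. For the XXZ chain in a field, Kitanine, Maillet and Terras \cite{KMT} obtained all correlation functions as multiple integrals. They combined a solution of the quantum inverse problem with Slavnov's determinant \cite{Sla} for the scalar product of an eigenvector with an arbitrary Bethe vector. The later theory of that chain, for instance \cite{GKS,JMS}, also rests on its rank-one structure.

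The Hubbard model needs two kinds of rapidities, and much less has been available; see \cite{book,KR}. Its critical exponents were predicted from the finite-size spectrum \cite{FK}. Correlation functions have been obtained at $U=\infty$ \cite{OS,IPA}, and at weak coupling by the renormalization group \cite{BFM}. Special mean values follow from conserved charges and their currents; see \cite{Fuk} for a general recent result. A determinant formula for the norm was conjectured by G\"ohmann and Korepin \cite{GK}.

The work closest to ours concerns other nested models. For $\mathfrak{gl}(2|1)$, a determinant for scalar products of vectors that satisfy part of the Bethe equations was found in \cite{HLPRS}. For $\mathfrak{gl}(2|1)$ and $\mathfrak{gl}(3)$, Hutsalyuk, Pozsgay and Pristy\'ak \cite{HPP} expanded mean values in series of LeClair--Mussardo type \cite{LM,Poz}. The series \eqref{result} belongs to this family. The difficulty with such series is to find the general term and to prove convergence at arbitrary density and coupling.

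We follow the four steps of \cite{KMT}. Local operators are expressed by operations that add or remove rapidities. Their action on a Bethe vector is put in a standard form. The resulting scalar products are evaluated, here as Pfaffians. Finally one takes the thermodynamic limit, in which the Pfaffian form gives the bound needed to sum the series.

The result has two limitations. At zero magnetization, where $\Lambda_0=\infty$, we prove the finite-size formula but not its limit. We also do not know whether the series can be reduced to finitely many integrals, as it can for the XXZ chain.

Section 2 describes the Bethe vectors and Section 3 the general tools. Section 4 explains the method on the norm. Section 5 treats arbitrary local operators on the finite ring, and Section 6 completes the proof of Theorem \ref{main}. The scalar product formulas are proved in two appendices.

\section{The Hubbard chain}

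Let $\eta=U/2$ and $s(w)=w-1/w$. Rapidities are lists $w=(w_1,\dots,w_N)$ and $\mu=(\mu_1,\dots,\mu_M)$; for dual vectors we call them $z$ and $\la$. We write $s_j=s(w_j)$, $t_k=s(z_k)$ and
\[
Q^\pm_\mu(s)=\prod_\al(s-\mu_\al\pm\eta),\qquad W_w(s)=\prod_j(s-s_j),\qquad f(\mu,\mu')=\frac{\mu-\mu'+2\eta}{\mu-\mu'} .
\]
A function of one or two rapidities applied to lists means the product over their elements. Put
\begin{equation}
C(w',\mu';w'',\mu'')=Q^-_{\mu''}(s(w'))\,Q^+_{\mu'}(s(w''))\,f(\mu',\mu'').
\end{equation}

A \emph{family} $F$ is a collection, indexed by $(N,M)$, of functions $F(w,\mu)$ antisymmetric in $w$ and symmetric in $\mu$. The shuffle product of two families is
\begin{equation}\label{shuffle}
(F*G)(w,\mu)=\sum\pm\,C(w',\mu';w'',\mu'')\,F(w',\mu')\,G(w'',\mu'').
\end{equation}
The sum is over all splittings of the two lists, and $\pm$ is the sign of the permutation $w\to(w',w'')$. The product is associative, because $C$ is multiplicative in both of its arguments. The poles at $\mu_\al=\mu_\gamma$ cancel in the sum.

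Let $\su_{x\up}$ and $\su_{x\dn}$ be the families whose only non-zero component is $w_1^x$, in degree $(1,0)$ and $(1,1)$ respectively. Then
\begin{equation}\label{anti}
\su_{x\sigma}*\su_{x\tau}=-\su_{x\tau}*\su_{x\sigma},\qquad \su_{0\up}*\su_{0\dn}=s_1-s_2 .
\end{equation}
For $\sigma=\tau=\dn$ this is the elementary fact that
\begin{equation}\label{sym}
f(\mu_1,\mu_2)(s_1-\mu_2-\eta)(s_2-\mu_1+\eta)+(\mu_1\leftrightarrow\mu_2)\quad\text{is symmetric in }s_1,s_2 .
\end{equation}
The Bethe vector on the sites $x,\dots,L-1$ is the vector-valued family
\begin{equation}\label{bethe}
\Psi_x=\sum\big(\su_{x_1\sigma_1}*\dots*\su_{x_N\sigma_N}\big)\,c^\dagger_{x_1\sigma_1}\cdots c^\dagger_{x_N\sigma_N}|0\rangle ,\qquad \Psi=\Psi_0 ,
\end{equation}
where each configuration is counted once, with $x\le x_1\le\dots\le x_N<L$. Up to normalization this is the usual nested wave function \cite{Woy}, \cite[Ch.~3]{book}. We use its two standard properties.

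First, for arbitrary $(w,\mu)$, the amplitudes in \eqref{bethe} solve the Schr\"odinger equation on $\mathbb Z$. At $h=0$ the eigenvalue is $E(w)=-\sum_j(w_j+1/w_j)$.

Second, $\Psi(z,\la)$ satisfies the eigenvalue equation on the ring if
\begin{equation}\label{BE}
z_k^L\,\sA_\la(z_k)=1,\qquad \sB_{z,\la}(\la_\al)=1,
\end{equation}
where
\[
\sA_\la(w)=\frac{Q_\la^+(s(w))}{Q_\la^-(s(w))},\qquad
\sB_{z,\la}(\nu)=-\frac{W_z(\nu+\eta)}{W_z(\nu-\eta)}\prod_\gamma\frac{\nu-\la_\gamma-2\eta}{\nu-\la_\gamma+2\eta}.
\]
For any splitting of $(w,\mu)$ these functions satisfy
\begin{equation}\label{rot}
\frac{C(w',\mu';w'',\mu'')}{C(w'',\mu'';w',\mu')}=\sA_\mu(w'')\,\sB_{w,\mu}(\mu'').
\end{equation}

The dual vector $\bar\Psi(z,\la)$ is defined by replacing $w^x$ with $z^{-x}$ and $\eta$ with $-\eta$. Up to a sign it is the transpose of $\Psi(1/z,-\la)$. We call rapidities \emph{real} if $z_j=e^{ik_j}$ and $\la_\al=2i\Lambda_\al$ with $k_j,\Lambda_\al\in\mathbb R$. In that case $\bar\Psi=\pm\Psi^\dagger$.

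For $N$ even and $M$ odd, a \emph{Lieb--Wu state} is the vector $\Psi$ attached to a solution $-\pi<k_1<\dots<k_N<\pi$, $\Lambda_1<\dots<\Lambda_M$, symmetric about $0$, of the following logarithmic form of \eqref{BE}:
\begin{equation}\label{log}
\begin{aligned}
Lk_j+\sum_\al2\arctan\frac{\sin k_j-\Lambda_\al}{u}&=\pi(2j-N-1),\\
\sum_j2\arctan\frac{\Lambda_\al-\sin k_j}{u}-\sum_\gamma2\arctan\frac{\Lambda_\al-\Lambda_\gamma}{2u}&=\pi(2\al-M-1).
\end{aligned}
\end{equation}
Goldbaum \cite{Gol} showed that such a solution exists and gives the ground state of its sector. Our proofs apply to every such solution and do not use this identification.

\section{Inverse problem and scalar products}

\subsection{Solution of the inverse problem}

Let $[\xi^x]$ denote a coefficient of the Laurent expansion at $\xi=0$. Define operations on families by $\cU_{x\sigma}F=\su_{x\sigma}*F$ and
\[
(\cL_{x\up}F)(w,\mu)=[\xi^x]\,\frac{F(\xi\cup w,\mu)}{C(\xi,\emptyset;w,\mu)},\qquad
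(\cL_{x\dn}F)(w,\mu)=[\xi^x]\,\frac{F(\xi\cup w,\nu\cup\mu)}{C(\xi,\nu;w,\mu)}\bigg|_{\nu=s(\xi)-\eta}.
\]

\begin{prop}\label{inverse}
$c_{x\sigma}\Psi_x=\cU_{x\sigma}\Psi_x$ and $c^\dagger_{x\sigma}\Psi_x=\cL_{x\sigma}\Psi_x$.
\end{prop}

\begin{proof}
The first identity is immediate from \eqref{anti} and \eqref{bethe}. For the second, expand an amplitude by \eqref{shuffle} and divide by $C$. A term in which $\xi$ is assigned to a factor at the site $x'$ is $O(\xi^{x'})$. It gains a further power of $\xi$ if $\xi$ shares its factor with some $\mu_\al$, or if $\nu$ shares its factor with some $w_j$. At order $\xi^x$ the new rapidities therefore occupy the factor $\su_{x\sigma}$. By \eqref{anti} this factor can be placed first, and then its cross factor cancels the denominator.
\end{proof}

Operators on Fock space commute with $\cU$ and $\cL$, so a product of operators at the first site is represented by the product of the operations in reverse order. Also $\Psi_{x+1}=(1-n_{x\up})(1-n_{x\dn})\Psi_x$.

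The operators on the first $m$ sites are spanned by the blocks
\[
O=\mathbf c_0^\dagger\cdots\mathbf c_{m-1}^\dagger\;P_0\;\big(c^\dagger_{y_1\tau_1}\cdots c^\dagger_{y_l\tau_l}\big)^\dagger ,\qquad y_1\le\dots\le y_l<m .
\]
Here $P_0$ projects on these sites being empty, and $\mathbf c_x^\dagger$ is one of $1,c^\dagger_{x\up},c^\dagger_{x\dn},c^\dagger_{x\up}c^\dagger_{x\dn}$. Let $\cL_x$ be $1,\cL_{x\up},\cL_{x\dn},\cL_{x\dn}\cL_{x\up}$ accordingly. Applying Proposition \ref{inverse} one site at a time gives $O\Psi=\mathbb O\Psi$, with
\begin{equation}\label{OO}
\mathbb O=\cU_{y_1\tau_1}\cdots\cU_{y_l\tau_l}\,\mathcal X_{m-1}\cdots\mathcal X_0,\qquad
\mathcal X_x=(1-\cU_{x\up}\cL_{x\up})(1-\cU_{x\dn}\cL_{x\dn})\,\cL_x .
\end{equation}

\subsection{Action on a general state}

\begin{lemma}\label{words}
If $O$ conserves $N$ and $M$, then $(\mathbb OF)(z,\la)$ is a finite sum of expressions
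\begin{equation}\label{word}
\sum\pm\oint\frac{d^r\xi}{(2\pi i)^r}\,P(z',\la';\xi)\,
\frac{C(z',\la';z'',\la'')}{C(\hat\xi,\nu;z'',\la'')}\,F(\hat\xi\cup z'',\nu\cup\la'').
\end{equation}
The sum is over splittings with $|z'|=n$ and $|\la'|=n'$, and the contours are circles with $1\gg|\xi_1|\gg\dots\gg|\xi_r|$. The list $\hat\xi$ consists of $n$ of the $\xi_i$, and $\nu$ consists of the values $s(\xi_i)-\eta$ for $n'$ members of $\hat\xi$. These data and the rational function $P$ depend only on $O$ and $\eta$. On sufficiently small and well separated circles, $P$ is regular for $(z',\la')$ in any given compact subset of $(\mathbb C^*)^n\times\mathbb C^{n'}$.
\end{lemma}

\begin{proof}
Expand \eqref{OO} into words and evaluate each word from the left. Each $\cL$ adds rapidities, and each $\cU$ removes some, possibly ones added earlier. By multiplicativity, the cross factors that involve the untouched rapidities $(z'',\la'')$ combine into the displayed ratio. All other factors go into $P$.

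A term that removes $\xi_i$ while keeping its partner $\nu_i$ contains the factor $s(\xi_i)-\nu_i-\eta=0$. So every surviving $\nu_i$ has its $\xi_i$ in $\hat\xi$. The simple poles of $P$ at coinciding $\la'$ cancel by symmetry, and every other denominator involves some $\xi_i$.
\end{proof}

We call $(z',\la')$ the \emph{marked roots}, $(\hat\xi,\nu)$ the \emph{sources}, and $(z'',\la'')$ the \emph{spectators}.

\subsection{Scalar products}

Scalar products are \emph{two-sided} families $F(w,\mu|z,\la)$, with $|w|=|z|=N$ and $|\mu|=|\la|=M$. They are multiplied as in \eqref{shuffle}, by splitting all four lists into parts $1$ and $2$. One uses both permutation signs and the cross factor
\[
\bC(1;2)=C(w^{(1)},\mu^{(1)};w^{(2)},\mu^{(2)})\;C(z^{(2)},\la^{(2)};z^{(1)},\la^{(1)}).
\]
A family with constant term $1$ is invertible. Let $\sT$ be multiplication by $\prod_jw_j/z_j$.

For the pair $\pi=(w_1|z_1)$ put $\res_\pi F=\lim_{w_1\to z_1}(1-w_1/z_1)F$. For $\pi=(\mu_1|\la_1)$ put $\res_\pi F=\lim_{\mu_1\to\la_1}2\eta(\mu_1-\la_1)F$. Both are families in the remaining variables.

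\begin{prop}\label{sum}
There is a two-sided rational family $\sZ$, with constant term $1$, such that
\begin{equation}\label{overlap}
\bar\Psi(z,\la)\,\Psi(w,\mu)=(\sZ*\sT^L\sZ^{-1})(w,\mu|z,\la).
\end{equation}
For $w_j,z_k\neq0$, the only poles of $\sZ^{\pm1}$ are simple poles at $w_j=z_k$ and $\mu_\al=\la_\gamma$, and
\begin{equation}\label{resZ}
\res_\pi\sZ=\bC(\cdot\,;\pi)\,\sZ,\qquad \res_\pi\sZ^{-1}=-\bC(\pi;\cdot)\,\sZ^{-1}.
\end{equation}
Moreover $\sZ^{\pm1}$ is $O(w_j^{-M})$ as $w_j\to0$, $O(w_j^{M-1})$ as $w_j\to\infty$, and $O(\mu_\al^{N-1})$ as $\mu_\al\to\infty$. The same bounds hold in the variables $1/z_k$ and $\la_\al$.
\end{prop}

This is the analogue of the sum formulas of Korepin and Reshetikhin \cite{Kor,Res}. It is proved in Appendix A.

For free parameters $\fa_j,\fb_\al$ define
\begin{equation}\label{F}
\cF=\sum\pm\,\bC(2;1)\,\sZ^{-1}(2)\,\sZ(1)\prod_{j\in2}a_j\prod_{\al\in2}b_\al,\qquad
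a_j=\fa_j\frac{\sA_\mu(w_j)}{\sA_\la(w_j)},\quad b_\al=\fb_\al\frac{\sB_{w,\mu}(\mu_\al)}{\sB_{z,\la}(\mu_\al)} .
\end{equation}
If $(z,\la)$ solves \eqref{BE}, then \eqref{rot} and \eqref{overlap} give
\begin{equation}\label{phys}
\bar\Psi(z,\la)\,\Psi(w,\mu)=\cF\quad\text{with}\quad \fa_j=w_j^L\sA_\la(w_j),\quad\fb_\al=\sB_{z,\la}(\mu_\al).
\end{equation}
For arbitrary parameters, \eqref{rot} and \eqref{resZ} give
\begin{equation}\label{resF}
\res_{(w_1|z_1)}\cF=(1-\fa_1)\,\bC(\cdot\,;\pi)\,\cF,\qquad
\res_{(\mu_1|\la_1)}\cF=(1-\fb_1)\,\bC(\cdot\,;\pi)\,\cF,
\end{equation}
with the remaining $\fa_j,\fb_\al$ unchanged.

We evaluate $\cF$ as a Gaussian Berezin integral, that is, as a Pfaffian. Take anticommuting variables with $\int\prod_j\bar\theta_j\theta_j\prod_\al\bar\beta_\al\beta_\al\bar\eps_\al\eps_\al=1$, and put
\begin{align*}
\phi(s)&=\sum_k\frac{\theta_k}{s-t_k}+\sum_\al\Big(\frac{\fb_\al\beta_\al}{s-\mu_\al+\eta}+\frac{\eps_\al}{s-\mu_\al-\eta}\Big),\\
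\psi(s)&=\phi(s)+\sum_\al\frac{2\eta\,(\beta_\al-\eps_\al)}{(s-\mu_\al)^2-\eta^2},
\qquad g=\frac{Q_\mu^+Q_\mu^-W_z}{Q_\la^+Q_\la^-W_w},\qquad g_j=\Res_{s=s_j}g,\\
\chi_j&=v_j\big[(1-a_j)\bar\theta_j+g_j\phi(s_j)\big],\qquad
v_j=\frac{Q_\la^+(s_j)}{Q_\mu^+(s_j)}\;\frac{w_j\prod_{l\ne j}(1+w_jw_l)}{\prod_k(1+w_jz_k)} .
\end{align*}
Let $\kappa(w,w')=(w-w')/(1+ww')$.

\begin{theorem}\label{pfaff}
As rational functions, $\cF=\Gamma\int e^{S}$, where
\begin{align}
S={}&\sum_j\bar\theta_j\big[\psi(s_j)-\fa_j\phi(s_j)\big]
+\sum_\al\Big\{\bar\beta_\al\big[\phi(\la_\al+\eta)-\psi(\la_\al-\eta)\big]+\bar\eps_\al\,\phi(\la_\al+\eta)\Big\}\nonumber\\
&+\sum_\al g'(\mu_\al-\eta)\,\fb_\al\,\eps_\al\beta_\al-\Big(\prod_l\frac{z_l}{w_l}\Big)\sum_{i<j}\kappa(w_i,w_j)\,\chi_i\chi_j ,\label{S}
\end{align}
and
\[
\Gamma(w,\mu|z,\la)=\frac{\det\big[(1-w_j/z_k)^{-1}\big]}{\det\big[(s_j-t_k)^{-1}\big]}\;
\frac{f(\mu,\la)}{\det\big[2\eta/(\mu_\al-\la_\gamma)\big]^2}\;
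\prod_j\frac{Q_\mu^+Q_\mu^-}{Q_\la^+}(s_j)\prod_k\frac{Q_\la^+Q_\la^-}{Q_\mu^-}(t_k).
\]
\end{theorem}

The proof is given in Appendix B.

\section{The norm}

From now on $(z,\la)$ is a real solution of \eqref{BE} with distinct $z_j$ and distinct $\la_\al$. The derivatives of the functions in \eqref{phys} at the roots are
\begin{equation}\label{XY}
\begin{aligned}
X_j&=z_j\,\partial_w\big(w^L\sA_\la\big)(z_j)=L+2\pi\cos k_j\sum_\al K_1(\sin k_j-\Lambda_\al),\\
Y_\al&=-\frac{\sB_{z,\la}'(\la_\al)}{2\eta}=-\frac\pi U\Big[\sum_jK_1(\Lambda_\al-\sin k_j)-\sum_\gamma K_2(\Lambda_\al-\Lambda_\gamma)\Big].
\end{aligned}
\end{equation}
Put $\Pi(z,\la)=Q^+_\la(t)\,Q^-_\la(t)\prod_{\al\ne\gamma}f(\la_\al,\la_\gamma)$.

We take the limit $(w,\mu)\to(z,\la)$ by Korepin's method \cite{Kor}. Since $\cF$ is affine in $\fa_j$,
\begin{equation}\label{step}
\cF=\cF\big|_{\fa_j=1}+(\fa_j-1)\,\partial\cF/\partial\fa_j .
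\end{equation}
By \eqref{resF} the first term is regular at $w_j=z_j$. The second tends to $X_j\,\bC(\cdot\,;\pi)$ times $\cF$ without the pair $\pi=(w_j|z_j)$. The same holds for $\fb_\al$, with $Y_\al$ in place of $X_j$. On the diagonal, $\bC(\cdot\,;\pi)$ is exactly the part of $\Pi$ that involves the removed root. Hence
\begin{equation}\label{normexp}
\frac{\bar\Psi\Psi}{\Pi(z,\la)}=\sum_{I,J}\ \prod_{j\notin I}X_j\prod_{\al\notin J}Y_\al\;R^1_{|I|,|J|}(z_I,\la_J).
\end{equation}
Here $I$ and $J$ run over subsets of indices, and $R^1$ is the diagonal value of $\cF/\Pi$ at $\fa_j=\fb_\al=1$.

To compute $R^1$ from Theorem \ref{pfaff}, note that
\[
\Gamma\sim\Pi\,\prod_j\big(-z_j-z_j^{-1}\big)\prod_\al\frac{\mu_\al-\la_\al}{2\eta}
\]
near the diagonal. We absorb the last two products by substituting in $S$
\begin{equation}\label{rescale}
\bar\theta_j\to-(z_j+z_j^{-1})\bar\theta_j,\qquad \bar\beta_\al\to-\bar\beta_\al/2\eta,\qquad \eps_\al\to(\la_\al-\mu_\al)\eps_\al .
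\end{equation}
Then $S$ has a finite limit, and $\eps_\al$ disappears from $\phi$ and $\psi$. It remains only in the terms $\bar\eps_\al[\eps_\al+\phi(\la_\al+\eta)]-g(\la_\al-\eta)\eps_\al\beta_\al$, so it can be integrated out together with $\bar\eps_\al$. The terms of $S$ attached to $j$ and to $\al$ become
\begin{equation}\label{spect}
\begin{gathered}
-(z_j+z_j^{-1})\,\bar\theta_j\,(\psi-\phi)(t_j),\\
\frac{\bar\beta_\al}{2\eta}\big[\psi(\la_\al-\eta)-\phi(\la_\al+\eta)\big]+g(\la_\al-\eta)\,\phi(\la_\al+\eta)\,\beta_\al ,\\
\text{and}\qquad\chi_j=v_j\big[g(t_j)\theta_j-(z_j+z_j^{-1})(1-a_j)\bar\theta_j\big].
\end{gathered}
\end{equation}
We have kept $g$ and $a_j$ for later use; for the norm both equal $1$. Then no term of $S$ contains two barred variables, so the terms with two unbarred variables do not contribute, and
\begin{equation}\label{R1}
R^1_{p,q}=\det\begin{pmatrix}0&\dfrac{-2\eta\,(z_j+z_j^{-1})}{(t_j-\la_\gamma)^2-\eta^2}\\[3mm]
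\dfrac1{(\la_\al-t_k)^2-\eta^2}&\dfrac2{(\la_\al-\la_\gamma)^2-4\eta^2}\end{pmatrix}.
\end{equation}
Thus \eqref{normexp} is the determinant of this matrix with $X_j$ and $Y_\al$ added on the diagonal. This is the Gaudin form of the norm conjectured in \cite{GK}.

\section{Correlation functions}

Let $\cF^\circ$ denote $\cF$ with $\fa=\fb=0$ for the sources and $\fa=\fb=1$ for all other rapidities. For lists $z,\la$ of lengths $p,q$, not subject to any equation, define
\begin{equation}\label{Rdef}
R^O_{p,q}(z,\la)=\frac{(\mathbb O\cF^\circ)(z,\la|z,\la)}{\Pi(z,\la)} ,
\end{equation}
where $\mathbb O$ acts on the variables $(w,\mu)$ by \eqref{word}.

\begin{theorem}\label{finite}
If $L$ exceeds a constant that depends only on $O$, then
\begin{equation}\label{expansion}
\frac{\bar\Psi\,O\,\Psi}{\Pi(z,\la)}=\sum_{I,J}\ \prod_{j\notin I}X_j\prod_{\al\notin J}Y_\al\;R^O_{|I|,|J|}(z_I,\la_J).
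\end{equation}
\end{theorem}

\begin{proof}
Insert \eqref{overlap} for $F$ in \eqref{word}, and group the terms according to the factor that receives each source. By \eqref{resF}, each group is regular when the spectators approach the diagonal.

Multiply all the radii by $\delta\to0$, which does not change the integrals. By the growth bounds of Proposition \ref{sum}, each group is $O(\delta^{-nM-n'N})$. It carries a further factor $\delta^L$ if some member of $\hat\xi$ lies in $\sT^L\sZ^{-1}$. The denominator in \eqref{word} has exact order $\delta^{-nM-n'N+2nn'}$, and $P$ grows at most like a fixed power of $1/\delta$. For large $L$ the groups with the factor $\delta^L$ therefore give zero.

If all of $\hat\xi$ lies in $\sZ$ and some $\nu_i$ lies in the other factor, the cross factor $s(\xi_i)-\nu_i-\eta$ vanishes. We may thus put $\fa=\fb=0$ for all sources.

Now apply \eqref{step} to each spectator. When a spectator is removed, the product of $\bC(\cdot\,;\pi)$ with its part of the ratio in \eqref{word} is again its part of $\Pi$. Collecting the terms with the same remaining roots gives \eqref{expansion}.
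\end{proof}

The integrand of \eqref{Rdef} is a single Pfaffian. Indeed, the Cauchy determinants in $\Gamma$ factorize as the spectators approach the diagonal. Every factor of $\Gamma$ that links a spectator to another rapidity then cancels against $\Pi$ and the two factors $C$. Making the substitution \eqref{rescale} for the spectators, we find
\begin{equation}\label{near}
\frac{C(z',\la';z'',\la'')}{C(\hat\xi,\nu;z'',\la'')}\;\frac{\cF^\circ(\hat\xi\cup z'',\nu\cup\la''\,|\,z'\cup z'',\la)}{\Pi(z,\la)}
=\frac{\Gamma(\hat\xi,\nu|z',\la')}{\Pi(z',\la')}\int e^{\hat S}.
\end{equation}
Here $\hat S$ is \eqref{S} with the terms attached to the spectators replaced by \eqref{spect}. It is a quadratic form in $2(p+q+n')$ variables.

The important point is that the products over spectators cancel in $g$, in $a_j$, in $v_j$ and in $\prod z_l/w_l$. For a spectator $j$, for example,
\[
g=\frac{Q_\nu^+Q_\nu^-W_{z'}}{Q_{\la'}^+Q_{\la'}^-W_{\hat\xi}},\qquad a_j=\frac{\sA_\nu(z_j)}{\sA_{\la'}(z_j)},\qquad
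v_j=\frac{Q_{\la'}^+(t_j)}{Q_\nu^+(t_j)}\,\frac{z_j}{1+z_j^2}\prod_{i=1}^n\frac{1+z_j\hat\xi_i}{1+z_jz'_i}.
\]
So every coefficient of $\hat S$ is one of finitely many fixed rational functions of the marked roots, the sources and at most two spectators. The sum over spectators in \eqref{result} is thus the Fredholm series of a bordered Pfaffian.

As an illustration take $O=n_{0\dn}$, for which one can use $\mathbb O=\cU_{0\dn}\cL_{0\dn}$. One finds $R^O_{1,1}=1/((t-\la)^2-\eta^2)$ and $R^O_{2,1}=0$. For $N=2$ and $M=1$, the ratio of \eqref{expansion} to \eqref{normexp} is then $1/L$, as it must be.

\begin{prop}\label{bound}
For each $\Lambda_*$ there is a constant $A$, depending also on $O$ and $U$, with the following property. The functions $R^O_{p,q}$ are continuous for real rapidities with $|\Lambda_\al|\le\Lambda_*$, and there
\[
|R^O_{p,q}|\le A^{p+q+1}(p+q+1)^{(p+q)/2}.
\]
\end{prop}

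\begin{proof}
Let each $z_j$ vary in the annulus $e^{-2\delta}\le|z|\le e^{\delta}$. Choose $\delta$ so small that $|\mathrm{Re}\,s(z)|\le\eta/2$ there. The circles in \eqref{word} can then be fixed independently of $p$ and $q$, because all singularities in a source variable come from its differences with single roots or other sources.

We first show that the left side of \eqref{near} is holomorphic near this domain. The poles of $\cF^\circ$ at $w_j=z_k$ and $\mu_\al=\la_\gamma$ have zero residue by \eqref{resF}. Those at $\mu_\al=\mu_\gamma$ cancel by symmetry, and those of $C$ at coinciding $\la$'s are cancelled by $1/\Pi$. Every other denominator either involves a source or is a difference of roots shifted by $\pm\eta$ or $\pm2\eta$, and none of these vanishes. The same is true when $\nu_i$ is a free variable in the disc $|\nu_i-s(\xi_i)+\eta|\le\eta$.

By the maximum principle it suffices to bound \eqref{near} when each $|z_j|$ equals $e^\delta$ or $e^{-2\delta}$, and each $\nu_i$ lies on the boundary of its disc. There all the quantities $1+z_iz_j$ and $s(\xi_i)-\nu_i\pm\eta$ stay away from zero. The prefactor on the right of \eqref{near} and the coefficients of $\hat S$ are therefore bounded by a constant $A_0$ independent of $p$ and $q$.

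By Hadamard's inequality, a Pfaffian of order $d$ with such entries is at most $(A_0^2d)^{d/4}$. Here $d=2(p+q+n')$, and \eqref{word} contains at most $2^{p+q}$ splittings. The bound follows.
\end{proof}

\section{Thermodynamic limit in a magnetic field}

The second equation of \eqref{log} with $\al=M$ gives $N\arctan\frac{\Lambda_M-1}u\le\pi M$. So $\Lambda_M\le1+u\tan(\pi M/N)$, which is bounded at non-zero magnetization, as claimed in the introduction. The next lemma adapts the positivity arguments of \cite{LW03}.

\begin{lemma}\label{condense}
Under the hypotheses of Theorem \ref{main}, $1/X_j$ and $1/Y_\al$ are $O(1/L)$ uniformly, and weakly
\[
\sum_j\frac{\delta_{k_j}}{X_j}\to\mathbf 1_{[-k_0,k_0]}\frac{dk}{2\pi},\qquad
\sum_\al\frac{\delta_{\Lambda_\al}}{Y_\al}\to-\frac U\pi\,\mathbf 1_{[-\Lambda_0,\Lambda_0]}\,d\Lambda .
\]
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. We may thus assume that $L^{-1}\sum\delta_{k_j}\to\hat\rho\neq0$ and $L^{-1}\sum\delta_{\Lambda_\al}\to\hat\sigma$, and that the two sets of roots converge to closed sets $\mathcal Q$ and $\mathcal S$. Let $\tau$ be the image of $\hat\rho$ under $k\mapsto\sin k$, and put
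\[
F=K_1*\hat\sigma,\qquad \rho(k)=\frac1{2\pi}+F(\sin k)\cos k,\qquad \sigma=K_1*\tau-K_2*\hat\sigma ,
\]
where $*$ now means convolution. By \eqref{XY}, $X_j/L-2\pi\rho(k_j)$ and $Y_\al/L+\pi\sigma(\Lambda_\al)/U$ tend to zero uniformly.

By \eqref{log}, consecutive roots are at least a constant times $1/L$ apart, so $\hat\rho$ and $\hat\sigma$ have bounded densities. The same equations give $\hat\sigma([x,y])=\int_x^y\sigma$ for $x,y\in\mathcal S$, and likewise for $\hat\rho$. Hence $\hat\sigma=\mathbf 1_{\mathcal S}\sigma$ and $\hat\rho=\mathbf 1_{\mathcal Q}\rho$. It remains to prove that $\sigma>0$ and $\rho>0$ everywhere. Then $\mathcal S$ and $\mathcal Q$ have no gaps, and the lemma follows.

Let $G_1$ have Fourier transform $1/(2\cosh u\omega)$, and let $G_2=K_1*G_1$. Both are positive with integral $1/2$. With $\sigma^c=\sigma-\hat\sigma$, Fourier transformation gives
\[
\sigma=G_1*\tau+G_2*\sigma^c,\qquad F=G_2*\tau-G_1*\sigma^c .
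\]
Iterating the first equation gives $\sigma>0$. The second then gives $F\le G_2*\tau$.

Let $\gamma(x)=1/(2\pi\sqrt{1-x^2})$ on $(-1,1)$, and $\gamma=0$ elsewhere. Since $\rho/|\cos k|=\gamma\pm F$, we have $\tau\le2\gamma+e$, where $e=\mathbf 1_{(-1,1)}\max(F-\gamma,0)$. We use the inequality $2G_2*\gamma<\gamma$ on $(-1,1)$. It is the strict positivity of the charge density at half filling and zero field, proved in \cite[Sect.~5]{LW03}. It gives $e\le G_2*e$, and integration shows that $e=0$. Therefore $F\le2G_2*\gamma<\gamma$ on $(-1,1)$, which means $\rho>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Divide \eqref{expansion} by $\prod_jX_j\prod_\al Y_\al$. By Lemma \ref{condense} and continuity, the sum over $|I|=p$ and $|J|=q$ tends to the $(p,q)$ term of the series in \eqref{result}. The omitted terms with coinciding indices contribute $O(1/L)$.

By Proposition \ref{bound} this sum is at most
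\[
A_1^{p+q+1}\,\frac{(p+q+1)^{(p+q)/2}}{p!\,q!},
\]
with $A_1$ independent of $L$. The bound is summable over $p$ and $q$, so dominated convergence applies and the series converges absolutely.

For $O=1$, formula \eqref{R1} shows that the limit is the Fredholm determinant of
\[
\begin{pmatrix}1&\cos k\;K_1(\sin k-\Lambda')\\ K_1(\Lambda-\sin k')&1+K_2(\Lambda-\Lambda')\end{pmatrix}
\]
on $L^2(-k_0,k_0)\oplus L^2(-\Lambda_0,\Lambda_0)$. Eliminate the first block, substitute $x=\sin k$, and use $K_2=K_1*K_1$. The determinant becomes $\det(1+\mathcal K)\ge1$. In particular $\Psi\ne0$ for large $L$, and \eqref{result} follows.
\end{proof}

\appendix
\section{The half-line scalar product}

We prove Proposition \ref{sum}. The scalar product on the single site $0$ is the family $\mathsf s$ that equals $1$ in degrees $(0,0),(1,0),(1,1)$ and $(s_1-s_2)(t_1-t_2)$ in degree $(2,1)$. By \eqref{bethe},
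\[
\bar\Psi\Psi=\mathsf s*\sT\mathsf s*\dots*\sT^{L-1}\mathsf s .
\]
Residues obey the rule
\begin{equation}\label{leib}
\res_\pi(F*G)=(\res_\pi F)*\big(\bC(\pi;\cdot)G\big)+\big(\bC(\cdot\,;\pi)F\big)*(\res_\pi G).
\end{equation}
For a pair $w_1=z_1$ with $s(w_1)=t$, the multipliers $\bC(\cdot\,;\pi)$ and $\bC(\pi;\cdot)$ are $\sD^+_t$ and $\sD^-_t$, where $\sD_t^\pm=Q^\pm_\mu(t)Q^\mp_\la(t)$. All such multipliers are automorphisms of the product.

\emph{The half-line.} Let $\sH$ be the scalar product on the sites $x\ge0$. It converges when all $|w_j|<|z_k|$, and it is determined by
\begin{equation}\label{H}
\sH=\mathsf s*\sT\sH .
\end{equation}
This expresses $(1-\prod w_j/z_j)\sH$ through components with fewer electrons. The Schr\"odinger equation on $\mathbb Z$ does the same for $(E(w)-E(z))\sH$, because only hopping across the bond $(-1,0)$ contributes. For $N\ge2$ these two multipliers are coprime. For $N=1$ we have $\sH=1/(1-w_1/z_1)$. By induction, $\sH$ has only simple poles at $w_j=z_k$, and it is polynomial in $\mu$ and $\la$.

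Let $\mathsf i$ be the family equal to $1$ in degrees $(0,0)$ and $(0,1)$. Then
\[
\res_{(w_1|z_1)}\sH=\sD_t^+\sH*\mathsf i .
\]
Indeed, both sides solve $F=\sD^+_t\mathsf s*\sT F$ and have the same components without electrons.

\emph{The spin part.} Define a family $\sK$ without electrons, with constant term $1$, by
\begin{equation}\label{K}
\sD_t^+\sK=\mathsf i*\sD_t^-\sK .
\end{equation}
The product $\sD^+_{t'}\mathsf i*\sD^-_t\mathsf i$ is symmetric in $t$ and $t'$. For $M=1$ this holds because $\sD_t^+-\sD^-_t=2\eta(\mu_1-\la_1)$, and for $M=2$ it follows from \eqref{sym}. Consequently $(\sD^+_{t'})^{-1}(\mathsf i*\sD_{t'}^-\sK)$ also solves \eqref{K}, so $\sK$ does not depend on $t$. (It is Izergin's function \cite{Ize}, but we do not need its determinant form.)

For $M=1$, $\sK=1/(2\eta(\mu_1-\la_1))$. The polynomial $\sD_t^+-\sD_t^-$ vanishes for all $t$ only if $\mu=\la$ up to order, which has codimension $M$. So for $M\ge2$ the recursion creates no new poles, and $\sK$ has only simple poles at $\mu_\al=\la_\gamma$. Taking residues in \eqref{K} and using uniqueness gives $\res_{(\mu_1|\la_1)}\sK=\bC(\cdot\,;\pi)\sK$.

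\emph{Conclusion.} Put $\sZ=\sH*\sK$. Iterating \eqref{H} and using $\sT\sK=\sK$ gives \eqref{overlap}. The first formula of \eqref{resZ} follows from \eqref{leib} and \eqref{K}. The second follows by applying \eqref{leib} to $\sZ*\sZ^{-1}=1$.

Each growth bound in the proposition is preserved by products, and hence by inversion. For $\sK$ the bounds follow by induction from \eqref{K}. For $\sH$ they follow by induction from \eqref{H}, or from its equivalent form
\begin{equation}\label{Hinv}
\sH^{-1}=\sT^{-1}\sH^{-1}*\sT^{-1}\mathsf s .
\end{equation}

\section{Proof of the Pfaffian formula}

Let $\cM$ be the matrix, of order $N+2M$, of the bilinear form in the first line of \eqref{S}. Put $\cF_0=\Gamma\det\cM$.

\subsection{The case $a_j=1$}

\begin{lemma}\label{det}
If all $a_j=1$, then $\cF=\cF_0$.
\end{lemma}

Fix generic $w$, $\mu$ and $b_\al$, and regard both sides as functions of $(z,\la)$. We show that both have the following properties.
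\begin{itemize}
\item[(a)] They are symmetric in $\la$, their only poles in $\la_\gamma$ are simple poles at the $\mu_\al$, and they are $O(\la_\gamma^{N-1})$ at infinity.
\item[(b)] After division by $\det[(1-w_j/z_k)^{-1}]$ they are Laurent polynomials in each $z_k$, with exponents between $1-M$ and $M-1$.
\item[(c)] They satisfy \eqref{resF}.
\item[(d)] They vanish when $\la_\gamma+\eta=t_k=\la_{\gamma'}-\eta$.
\end{itemize}

\emph{The function $\cF$.} Properties (a) and (c) follow from Proposition \ref{sum}. Property (d) is preserved by products, since the cross factor vanishes unless the three variables lie in the same part. It is vacuous for $\mathsf s$ and $\sK$, so it holds for $\sH$, $\sZ^{\pm1}$ and $\cF$.

For (b) we must improve the growth bounds by one power at $z_1=\infty$ and at $z_1=0$. The map $\partial F=\lim_{z_1\to\infty}z_1^{-M}F$ is a derivation, with values in families that have one more $w$ than $z$. Its signs are fixed by attaching an anticommuting symbol to each $w_j$ and $z_k$. From \eqref{anti},
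\[
\partial\mathsf s=\su_{0\up}*\mathsf s=\mathsf s*\su_{0\up}.
\]
Since $\partial\sT\sH=0$, equation \eqref{H} gives $\partial\sZ=\su_{0\up}*\sZ$, and hence $\partial\sZ^{-1}=-\sZ^{-1}*\su_{0\up}$. Now $\cF=(b\,\sZ^{-1})*\sZ$, where $b$ is multiplication by $\prod b_\al$. This multiplier fixes $\su_{0\up}$, which contains no $\mu$. Therefore $\partial\cF=0$.

At the origin use $\partial'F=\lim_{z_1\to0}z_1^{-1}t_1^{-M}F$. Equation \eqref{Hinv} gives $\partial'\sZ^{-1}=\sZ^{-1}*\su_{-1,\up}$, and $\partial'\cF=0$ follows in the same way. This proves (b).

\emph{The function $\cF_0$.} We may take $\psi(s_j)-\fa_j\phi(s_j)$, $\phi(\la_\al+\eta)$ and $\psi(\la_\al-\eta)$ as the rows of $\cM$. At $w_1=z_1$ one entry is singular, namely $(1-\fa_1)/(s_1-t_1)$. At $\mu_1=\la_1$ one $2\times2$ block is singular, with leading determinant $(1-\fb_1)/(\mu_1-\la_1)^2$. With the explicit form of $\Gamma$, this gives (c). On the locus in (d), $\Gamma$ has a double zero and only one column of $\cM$ is singular. This gives (d).

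All other possible poles in $\la$ and $t$ cancel, as follows.
\begin{itemize}
\item At coinciding $t$'s two columns agree. At coinciding $\la$'s two pairs of rows agree.
\item At $t_k=\la_\gamma\pm\eta$ and at $\la_\gamma=\mu_\al+2\eta$, one column has a simple pole and $\Gamma$ vanishes.
\item At $\la_\gamma=\mu_\al-2\eta$ the singular entry is multiplied by $\fb_\al$, which vanishes there.
\item At $s_j=\la_\gamma\pm\eta$, $\fa_j$ is infinite or zero, and the row $j$ becomes proportional to one of the rows $\gamma$.
\item At $t_k=\mu_\al\pm\eta$, $\fb_\al$ is zero or infinite, and the sum of the columns $\beta_\al$ and $\eps_\al$ becomes proportional to the column $\theta_k$.
\end{itemize}
As $\la_\gamma\to\infty$, we have $\Gamma=O(\la_\gamma^{N+2})$. The two rows $\gamma$ are $O(\la_\gamma^{-1})$, and their difference is $O(\la_\gamma^{-2})$. This gives (a).

As $t_k\to\infty$, the quotient of $\Gamma$ by $\det[(1-w_j/z_k)^{-1}]$ is $O(t_k^{M+1})$. The column $\theta_k$ behaves like $-1/t_k$ times the column given by $\phi=\psi=1$. The pair $\phi=Q_\la^-/Q_\mu^-$, $\psi=Q_\la^+/Q_\mu^+$ is a combination of that column and the columns $\eps_\al$, and every row annihilates it. Hence $\det\cM=O(t_k^{-2})$, which gives (b).

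\emph{Uniqueness.} We use induction on $N+M$ and specialization to strings, a standard device for shuffle algebras \cite{FHHSY}. Let
\[
\mathcal E=(\cF-\cF_0)\big/\det[(1-w_j/z_k)^{-1}] .
\]
By (c) and induction, $\mathcal E$ vanishes at $z_k=w_j$ and is a polynomial of degree at most $N-1$ in each $\la_\gamma$. If $N=0$ or $M=0$, then (a) and (b) force $\mathcal E=0$.

Otherwise suppose that $\mathcal E\ne0$. Specialize the $\la$'s to $p$ arithmetic progressions of step $2\eta$ with free starting points. Choose $p$ minimal such that the restriction of $\mathcal E$ is not identically zero.

Let the first progression have length $l$. In its starting point, $\mathcal E$ has degree at most $l(N-1)$. It has $N(l-1)$ zeros from (d). By minimality it has $2(p-1)$ further zeros, where this progression joins another at either end. Hence $N\ge2p-2+l\ge2p-1$.

In the variable $z_1$, the restriction has $N$ zeros at the $w_j$ and $2(M-p)$ zeros from (d). By (b) their total is at most $2M-2$, so $N\le2p-2$. This contradiction proves Lemma \ref{det}.

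\subsection{Interpolation}

The function $\Gamma\int e^S$ satisfies \eqref{resF} for the same reason as $\cF_0$: the singular entries saturate the variables attached to the pair. By taking residues it therefore suffices to treat $N$ even and $M\ge1$.

Fix generic $z,\la,\mu,\fb$. Choose a polynomial $r$ of large degree $d$, generic subject to $r(z_k)\sA_\la(z_k)=1$, and put $\fa_j=r(w_j)\sA_\la(w_j)$. This is no restriction, because the values $r(w_j)$ can be varied freely. Write
\[
a=r\sA_\mu,\qquad D=Q_\mu^-\,(a-1),\qquad w^*=-1/w .
\]
By \eqref{rot}, \eqref{resF} and the growth bounds, $\cF$ is a Laurent polynomial in each $w_j$, with exponents in $[-M,d+M-1]$. The exponents of $D$ span $[-M,d+M]$. Lagrange interpolation and Lemma \ref{det} thus give
\begin{equation}\label{lagr}
\cF(w)=\prod_jD(w_j)\;\sum\Res\frac{\cF_0(\zeta)\,d^N\zeta}{\prod_j(w_j-\zeta_j)D(\zeta_j)},
\end{equation}
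with residues at the zeros of $D$ in each variable. Taking the residues at the points $w_j$ instead gives $\cF_0(w)$.

Let $\mathcal V$ be the $N$-dimensional space of pairs $(\phi,\psi)$ with numerical coefficients that satisfy $\phi(\la_\al+\eta)=\psi(\la_\al-\eta)=0$ for all $\al$. To such a pair attach the Laurent polynomial
\[
\varphi(w)=\frac{Q_\mu^+Q_\mu^-W_z}{Q_\la^+\prod_k(w-z_k)}\,\big(\psi-r\sA_\la\,\phi\big).
\]
Then $\cF_0$ is a constant times $\det[\varphi_n(w_j)]\,\Delta(w)/\Delta(s)$. Here $\varphi_n$ comes from a basis of $\mathcal V$, and $\Delta$ is the Vandermonde product.

Antisymmetrize \eqref{lagr} in $\zeta$ by Cauchy's determinant. Then use the Schur-type identity \cite{Ste}
\[
\frac{\Delta(\zeta)^2}{\Delta(s(\zeta))}=\prod_j\zeta_j^{N-1}\prod_{i<j}\kappa(\zeta_i,\zeta_j)=\prod_j\zeta_j^{N-1}\,\Pf\big[\kappa(\zeta_i,\zeta_j)\big].
\]
De Bruijn's formula \cite{dB} turns the sum of a Pfaffian times a determinant into a Pfaffian. We obtain $\cF/\cF_0=\Pf\mathbb A/\Pf\mathbb A_0$, for the skew form on $\mathcal V$
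\[
\mathbb A(\varphi,\tilde\varphi)=\sum_{D(\zeta)=D(\zeta')=0}\kappa(\zeta,\zeta')\,\Res_\zeta h\;\Res_{\zeta'}\tilde h,\qquad
h=\frac{w^{N-1}\varphi(w)}{D(w)\prod_j(w-w_j)} .
\]
The form $\mathbb A_0$ is the same sum taken over the points $w_j$.

The function $h$ is regular at $0$ and is $O(w^{-2})$ at infinity. The residue theorem, applied first in $\zeta'$ and then in $\zeta$, gives
\[
\mathbb A-\mathbb A_0=-\sum\Res\ h(w)\,\tilde h(w^*)\,ds(w),
\]
with residues at the zeros of $D$ and at the points $w_j^*$. Since the left side is skew, we may replace this differential by its skew part in $\varphi,\tilde\varphi$. Using $(w-w_j)(w^*-w_j)=-w_j(s-s_j)$, one finds that the skew part is
\[
\frac{\Theta(s)}{2\prod_lw_lz_l}\Big(\frac1{1-a(w^*)}-\frac1{1-a(w)}\Big)ds,\qquad \Theta=g\,(\psi\tilde\phi-\phi\tilde\psi).
\]
On $\mathcal V$ the function $\Theta$ has only simple poles, at $s_j$ and $\mu_\al\pm\eta$, and it is $O(s^{-3})$ at infinity. Moreover $a=0$ over $\mu_\al-\eta$ and $a=\infty$ over $\mu_\al+\eta$. The residue theorem for $\Theta\,ds/(1-a)$ on the $w$-sphere now eliminates the zeros of $D$:
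\begin{equation}\label{AA}
\mathbb A=\mathbb A_0-\frac{\mathbb B}{\prod_lw_lz_l},\qquad
\mathbb B=\sum_j\frac{\Res_{s_j}\Theta}{1-a_j}+\sum_\al\Res_{\mu_\al-\eta}\Theta .
\end{equation}

Use $y_j=\psi(s_j)-\fa_j\phi(s_j)$ as coordinates on $\mathcal V$. By the Schur-type identity, the inverse of the matrix $\kappa(w_i,w_j)$ has entries $\kappa(w_i,w_j)/d_id_j$, where $d_i=\prod_{l\ne i}\kappa(w_i,w_l)$. It follows that
\[
(\mathbb A_0^{-1})_{ij}=\Big(\prod_lz_l\Big)^2\kappa(w_i,w_j)\,(1-a_i)v_i\,(1-a_j)v_j .
\]
Wick's theorem and \eqref{AA} then give $\det\cM\cdot\Pf\mathbb A/\Pf\mathbb A_0=\int e^{S'}$. Here $S'$ is the first line of \eqref{S} plus
\[
\sum_j\frac{g_j\,y_j\,\phi(s_j)}{1-a_j}+\sum_\al g'(\mu_\al-\eta)\fb_\al\eps_\al\beta_\al
-\Big(\prod_l\frac{z_l}{w_l}\Big)\sum_{i<j}\kappa(w_i,w_j)(1-a_i)v_i(1-a_j)v_j\,\bar\theta_i\bar\theta_j .
\]
The shift $\bar\theta_j\to\bar\theta_j+g_j\phi(s_j)/(1-a_j)$ removes the first sum and turns $S'$ into $S$. This proves Theorem \ref{pfaff}.

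\end{document}
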